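# Griffiths singularities in spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Edwards–Anderson model on $\mathbb Z^d$, $d\ge2$, is studied in a uniform field $h$. For Gaussian couplings and every sufficiently high temperature, the quenched pressure is smooth but not analytic at $h=0$. Its derivatives of large even order $k$ alternate in sign and grow like $(k!)^2$ times an exponential, whose rate is identified to leading order in the temperature. The Lee–Yang theorem, which fails for this model, is replaced by exponential bounds showing that a zero near the origin is much more likely to lie on the imaginary axis than off it. Finally, non-analyticity is proved for the strongly diluted $\pm J$ model.

## 1. Introduction

In the theory of disordered magnets, Griffiths [11] discovered that the free energy of a diluted Ising ferromagnet can fail to be analytic in the field at temperatures where the system is paramagnetic (see also Sütő [18]). Arbitrarily large undiluted regions occur somewhere in the lattice, and they produce zeros of the partition function arbitrarily close to $h=0$. By the Lee–Yang theorem [13], all zeros are purely imaginary, so their contributions cannot cancel. Bray and Huifang [3] predicted that their density vanishes like $\exp(-\mathrm{const}/|h|)$.

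Let us consider the torus $T=(\mathbb Z/n\mathbb Z)^d$, $d\ge2$, which has $V=n^d$ sites. Its nearest-neighbor edges carry i.i.d. real variables $J_e$, with probability and expectation denoted by $\mathbb P$ and $\mathbb E$. For $\beta>0$, put $K_e=\beta J_e$ and
$$
Z_n(h)=\sum_{\sigma\in\{\pm1\}^T}\exp\Big(\sum_{e=xy}K_e\sigma_x\sigma_y+hM\Big),\qquad M=\sum_{x\in T}\sigma_x .
$$
The *quenched pressure* $p(h)$ is the limit of $p_n(h)=V^{-1}\mathbb E\log Z_n(h)$. Except in Section 6, we assume that, for some $\alpha,c_0>0$,
$$
\lim_{u\to\infty}\frac{\log\mathbb P(J>u)}{u^\alpha}=\lim_{u\to\infty}\frac{\log\mathbb P(|J|>u)}{u^\alpha}=-1,
\qquad \mathbb P(|J|\le u)\ge u^{c_0}\ \text{ for small }u>0. \tag{H}
$$
Every nondegenerate Gaussian law satisfies (H) with $\alpha=2$, once its scale is absorbed in $\beta$.

Randeria, Sethna and Palmer [16] argued, on dynamical grounds, that spin glasses also have a Griffiths phase. The rigorous work has mostly concerned regularity. High-temperature expansions were developed by Berretti [2] and by Fröhlich and Imbrie [9], and von Dreifus, Klein and Perez [7] proved infinite differentiability. Cassandro, Olivieri and Tirozzi [4] gave a non-analytic example, in one dimension with long-range interactions.

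For nearest-neighbor spin glasses, the obstacle is that the zeros leave the imaginary axis. Their accumulation at the origin then no longer implies that the pressure is singular on the real line. Matsuda, Nishimori and Hukushima [14] observed numerically, for the $\pm J$ model, that the zeros nearest the origin are imaginary, and gave evidence for a singularity. We know of no earlier proof that the Edwards–Anderson pressure is singular in the field in its paramagnetic phase.

Our first goal is to locate the zeros. Let $y_n$ be the smallest modulus of a purely imaginary zero of $Z_n$, and $\zeta_n$ the smallest modulus of any other zero, with $\min\varnothing=\infty$. A variational constant $A=A(d,\alpha)\in(0,\infty)$ is defined in Section 2, and we put
$$\lambda=A\beta^{-\alpha}.$$
Theorem 4.1 says that, for small $\beta$ and up to a small relative error in the exponents,
$$
\mathbb P\Big(y_n\le\frac{\pi}{2t}\Big)\approx e^{-\lambda t},\qquad \mathbb P\Big(\zeta_n\le\frac{\pi}{t}\Big)\lesssim e^{-\lambda t}.
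$$
So, at a given probabilistic cost, the imaginary zeros come twice as close to the origin as the others.

Our second goal is to deduce the singularity. Theorem 5.1 states that, for every $\varepsilon\in(0,1)$, every sufficiently small $\beta>0$ and every large even $k$,
$$
\Big(\frac{2(1-\varepsilon)}{\pi\lambda}\Big)^k(k!)^2\le(-1)^{k/2+1}p^{(k)}(0)\le\Big(\frac{2(1+\varepsilon)}{\pi\lambda}\Big)^k(k!)^2 .
$$
In particular, **the pressure of the Gaussian Edwards–Anderson model is not analytic at $h=0$, at any sufficiently high finite temperature and in any dimension $d\ge2$.**

The factor two also applies to bounded couplings: Theorem 6.1 establishes the singularity for a diluted $\pm J$ model. We do not treat the undiluted $\pm J$ model, nor the whole paramagnetic range of temperatures.

Section 2 introduces ferromagnetic patterns and their cost. Section 3 contains a substitute for the Lee–Yang theorem, a coupling and a factorization of $Z_n$. The bounds on the zeros are proved in Section 4, and those on the derivatives in Section 5. Section 6 deals with dilution.

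## 2. Ferromagnetic patterns

We first fix some notation. Brackets denote Gibbs expectations, at zero field unless otherwise stated, and a superscript indicates a boundary condition or a conditioning. The box $B(x,L)$ consists of the sites at $\ell^\infty$-distance at most $L$ from $x$. The set $E_L(X)$ consists of the edges with an endpoint in $\bigcup_{x\in X}B(x,L)$.

The following classical facts will be used.

**(F1)** *The inequalities of Griffiths and Ginibre* [8, 10]. For any real couplings $K$ and any boundary condition $\tau$,
$$|\langle\sigma_x\rangle^\tau_{\Lambda,K}|\le\langle\sigma_x\rangle^+_{\Lambda,|K|}.$$
For $K\ge0$, the free and plus correlations are nonnegative and nondecreasing in $K$. The plus correlations are nonincreasing in $\Lambda$.

**(F2)** *Comparison with independent bond percolation* [12]. For $K\ge0$, the magnetization $\langle\sigma_x\rangle^+_{\Lambda,K}$ lies between the probabilities of $\{x\leftrightarrow\Lambda^c\}$ for the edge parameters $\tanh K_e$ and $\min(1,2K_e)$. With free boundary condition, $\langle\sigma_x\sigma_y\rangle$ is at least the probability of $\{x\leftrightarrow y\}$ for the parameters $\tanh K_e$.

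**(F3)** A given site belongs to at most $(2d)^{2j}$ connected sets with $j+1$ sites. The same bound holds for trees.

Fix $\delta=e^{-8}(2d)^{-9}$, so that $(2d)^2(2d\delta)^{1/4}=e^{-2}$. A site is *hot* if some incident edge has $|K_e|>\delta$, and *cold* otherwise.

A *pattern* is a finitely supported family $K$ of nonnegative couplings on $\mathbb Z^d$. Its *cost* is $S(K)=\sum_eK_e^\alpha$. For any nonnegative couplings and any finite set $X$, put
$$
b_L(x;K)=\langle\sigma_x\rangle^+_{B(x,L),K},\qquad m_L(X;K)=\sum_{x\in X}b_L(x;K).
$$
For $\theta\in(0,1]$, define
$$
a(L,\theta)=\inf_{K,X}\frac{S(K)+\theta|X|}{m_L(X;K)},\qquad A=\inf_{\theta}\,\sup_L\,a(L,\theta),
$$
where the first infimum is over patterns and finite sets with $m_L(X;K)>0$. By (F1), $a(L,\theta)$ is nondecreasing in $L$. The constant $A$ is the cheapest cost of one unit of long-range magnetization.

**Lemma 2.1.** *We have $A>0$ and $A_1:=\sup_{L,\theta}a(L,\theta)<\infty$. Moreover, if $n>2L+3$, then for all real couplings on $T$ and all $X\subset T$,*
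$$
a(L,\theta)\,m_L(X;|K|)\le\sum_{e\in E_L(X)}|K_e|^\alpha+\theta|X|. \tag{1}
$$

*Proof.* Choose $K_0$ such that the plus phase with constant coupling $K_0$ has magnetization at least $1/2$. Taking $K=K_0$ on a large cube gives $a(L,\theta)\le2(dK_0^\alpha+1)$.

For positivity, use the upper bound in (F2). An open self-avoiding path from $x$ to $B(x,L)^c$ either starts with $L$ edges of coupling at most $\delta$, or reaches a hot site after $j<L$ such edges. Since $4d\delta\le1/2$, summing over $x$ and over the paths gives
$$
m_L(X;K)\le2^{-L}|X|+2\,\#\{\text{hot sites}\}\le2^{-L}|X|+4\delta^{-\alpha}S(K).
$$
Hence $a(L,\theta)\ge\min(\delta^\alpha/4,\,2^L\theta)$, and $A\ge\delta^\alpha/4$.

To obtain (1), lift $X$ and $|K|\mathbf 1_{E_L(X)}$ periodically to $\mathbb Z^d$. Apply the definition of $a(L,\theta)$ to a large cube of periods, and divide by their number. ∎

A nearly optimal pattern could be thin or disconnected. The next lemma packs it into a cube. The *cell* of side $\ell$ is $\{0,\dots,\ell\}^d$, and its *interior* is $\{1,\dots,\ell-1\}^d$.

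**Lemma 2.2.** *For every $\eta>0$ there is $\rho>0$ with the following property. For all large $\ell$, some pattern $K^*$, supported on the edges touching the interior of the cell, satisfies*
$$
\sum_{x\in\mathrm{interior}}\langle\sigma_x\rangle^+_{\mathrm{interior},K^*}\ge\rho\ell^d,\qquad S(K^*)\le(1+\eta)A\rho\ell^d .
$$

*Proof.* Fix $\kappa\in(0,1/2)$ with $(1+2\kappa)/(1-2\kappa)\le1+\eta$, and fix $\theta$ with $\sup_La(L,\theta)<(1+\kappa)A$. For a large $L$ to be chosen, take $K$ and $X$ such that
$$S(K)+\theta|X|\le(1+\kappa)A\,m_L(X;K).$$
Put $u=\kappa/|X|$ and $\rho_0=u\,m_L(X;K)$. Then
$$\rho_0\ge\frac{\kappa\theta}{(1+\kappa)A},$$
and this lower bound does not depend on $L$.

Let $\Xi\subset\mathbb Z^d$ contain each site independently with probability $u$. Superpose translates of $K$ by setting $\tilde K_e=\max_{z\in\Xi}K_{e-z}$. The mean cost of $\tilde K$ per site is at most $uS(K)\le(1+\kappa)A\rho_0$. By (F1), considering the event that exactly one translate of $X$ covers $x$,
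$$
\mathbb E\,b_L(x;\tilde K)\ge u(1-u)^{|X|-1}m_L(X;K)\ge(1-\kappa)\rho_0 .
$$
The fields $\tilde K$ and $b_L(\cdot\,;\tilde K)$ are bounded, stationary and finitely dependent. We may therefore fix a realization in which the spatial averages of the cost and of $b_L$ over the cells converge to their means.

Let $H$ be the set of sites having a coordinate in $L\mathbb Z$. Obtain $K^*$ from $\tilde K$ by raising to $d\log L$ every smaller coupling between two sites of $H$, and then keeping only the edges that touch the interior. The extra cost per site is asymptotically at most $d^2(d\log L)^\alpha/L$.

Each $y\in H$ is joined to $(L\mathbb Z)^d$ by at most $dL$ edges of $H$. The points of $(L\mathbb Z)^d$ are linked by segments of $L$ such edges, which form a copy of $\mathbb Z^d$. In the percolation with parameter $\tanh(d\log L)$, a segment contains a closed edge with probability at most $2L^{1-2d}$. Peierls' estimate and (F2) then give, uniformly in $\ell$,
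$$1-\langle\sigma_y\rangle^+\le C L^{1-2d},\qquad C=C(d).$$

Let $x\notin H$ be at distance more than $L+1$ from the boundary of the cell. The component of $H^c$ containing $x$ lies in $B(x,L)$. By a union bound, all its neighbors are plus except with probability $CL^{-d}$. The Markov property and (F1) yield
$$
\langle\sigma_x\rangle^+\ge b_L(x;\tilde K)-CL^{-d}.
$$
This also holds for $x\in H$, and the remaining sites have nonnegative magnetization.

Now choose $L$ so large that $CL^{-d}\le\kappa\rho_0/2$ and the extra cost per site is at most $\kappa A\rho_0/2$. For large $\ell$, the total magnetization is at least $(1-2\kappa)\rho_0\ell^d$ and the cost is at most $(1+2\kappa)A\rho_0\ell^d$. Take $\rho=(1-2\kappa)\rho_0$. ∎

## 3. Three tools

The statements of this section hold for fixed couplings. Put
$$\varphi(h)=Z_n(h)/Z_n(0)=\langle e^{hM}\rangle .$$
This is an even entire function, real on both coordinate axes.

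Our first tool replaces the Lee–Yang theorem. It is a stable form of an elementary sign argument for cosine transforms, of the kind used by Pólya [15].

**Lemma 3.1.** *For every $\eta\in(0,1)$ there is $\kappa>0$ with the following property. Let $Y$ be a real random variable with $|Y|\le t$. Let $\psi$ be analytic near the disc $|h|\le2\pi/t$ and real on both axes, and suppose that $|\psi(h)-E\cosh(hY)|\le\kappa$ on this disc. Then:*

- *$\psi$ has no zero with $|h|\le(1-\eta)\pi/(2t)$;*
- *all zeros of $\psi$ with $|h|\le(1-\eta)\pi/t$ are purely imaginary.*

*Proof.* We may take $t=1$. Write $h=x+iy$ and $g(h)=\psi(h)-E\cosh(hY)$. The identity $\operatorname{Re}\cosh(hY)=\cosh(xY)\cos(yY)$ gives the first assertion for small $\kappa$. It also excludes real zeros.

Let $|h|\le(1-\eta)\pi$. The function $\operatorname{Im}g$ vanishes on both axes, and Cauchy's estimate gives $|g''|\le\kappa$ on the disc of radius $\pi$. Hence $|\operatorname{Im}g(h)|\le\kappa|xy|$. On the other hand,
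$$
|\operatorname{Im}E\cosh(hY)|=|E\sinh(xY)\sin(yY)|\ge c_\eta|xy|\,EY^2,\qquad c_\eta=\frac{\sin((1-\eta)\pi)}{(1-\eta)\pi}.
$$
If $c_\eta EY^2>\kappa$, there is therefore no zero with $xy\ne0$. Otherwise $|\psi(h)-1|\le\kappa+\kappa\cosh(\pi)/c_\eta$, and for small $\kappa$ there is no zero at all. ∎

The second tool is the disagreement coupling of van den Berg and Maes [1]. Write $c(U)$ for the number of cold sites of $U$.

**Lemma 3.2.** *Let the field be real, and let $\tau,\tau'$ be two configurations on $I\subset T$. There is a coupling $\hat P$ of the two conditional Gibbs measures, together with a random set $D\subset T\setminus I$, with the following properties. Denote by $\omega,\omega'$ the two configurations on $D$, and put $\Delta=\{x\in D:\omega_x\ne\omega'_x\}$.*

1. *Given $(D,\omega,\omega')$, the two copies have the laws $\langle\cdot\rangle^{\tau\omega}$ and $\langle\cdot\rangle^{\tau'\omega'}$, and they agree outside $I\cup D$.*
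2. *Every site of $D$ is adjacent to $\Delta\cup\{\tau\ne\tau'\}$, and every component of $\Delta$ is adjacent to $\{\tau\ne\tau'\}$.*
3. *For every set $U$, we have $\hat P(U\subset\Delta)\le(2d\delta)^{c(U)}$.*

*Proof.* As long as an unrevealed site is adjacent to a disagreement, reveal the first such site, using an optimal coupling of its two conditional laws. When no such site remains, the Markov property allows the other spins to be sampled identically. This gives the first two assertions.

Under any conditioning, the probability that a given cold spin equals $+1$ lies in a fixed interval of length at most $2d\delta$. So each revealed cold site disagrees with conditional probability at most $2d\delta$, which gives the third assertion. ∎

The third tool separates a rare region from the rest of the torus. Put
$$s=\lceil\log V\rceil,\qquad w(U)=|U|-2c(U).$$
Thus $w$ counts hot sites minus cold sites. A set $Q$ is *shielding* if $w(U)\le0$ for every connected $U\subset T\setminus Q$ with $|U|\ge s$.

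**Proposition 3.3.** *There are $c,C>0$, depending only on $d$, with the following property. Let $Q$ be shielding and put $W=\langle M\mid\sigma_Q\rangle$. Then, for $|h|\le c/s^2$,*
$$
\varphi(h)=e^{G(h)}\psi(h),\qquad \psi(h)=\big\langle e^{hW+r(h)}\big\rangle,\qquad |r(h)|\le C|Q|s^3|h|^2 .
$$
*Here $r(h)$ is a function of $\sigma_Q$, while $G$ is analytic, real on both axes, and satisfies $G(0)=0$.*

In particular, $\psi$ is analytic, is real on both axes, and has the same zeros as $\varphi$ in this disc. The passage from mixing to absence of zeros goes back to Dobrushin and Shlosman [6]. Shao and Shi [17] use an induction on pinned spins closely related to the one below. We need in addition the first-order term $hW$.

*Proof of Proposition 3.3.* Let $I\supset Q$, and let $\tau,\tau'$ be configurations on $I$ that differ at a single site $v$. Apply Lemma 3.2 at zero field. The set $\Delta\cup\{v\}$ is connected, and $\Delta$ has at most $2d$ components. Those with at least $s$ sites are at least half cold. Hence $c(\Delta)\ge|\Delta|/4$ whenever $|\Delta|\ge4ds$. By (F3) and the choice of $\delta$,
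$$
\hat P(|\Delta|=j)\le e^{-2j}\qquad(j\ge4ds). \tag{2}
$$
Put $\xi=2d(|\Delta|+1)$. This bounds both $|D|$ and $|\partial M|$, where $\partial M$ is the magnetization of the second copy minus that of the first. By (2), there is $C_1=C_1(d)\ge4$ such that
$$
\hat E\big[\xi^i e^{\xi/(2ds)}\big]\le C_1s^i\qquad(i=1,2). \tag{3}
$$

Let $F_\tau(h)=\langle e^{hM}\rangle^\tau$, where $M$ includes the pinned spins. Put $\epsilon=C_1s|h|$, and choose $c$ so that $2\epsilon+|h|\le1/(2ds)$ for $|h|\le c/s^2$. We claim that, for every $I\supset Q$, all the $F_\tau$ are nonzero, and
$$
|F_{\tau'}/F_\tau-1|\le\epsilon\quad\text{if }\tau,\tau'\text{ differ at one site}. \tag{4}
$$

We use downward induction on $I$. For $I=T$, the ratio is $e^{\pm2h}$ and the claim holds. Suppose that it holds for all sets strictly containing $I$.

Pin one more spin. Then $F_\tau$ is a convex combination of the two resulting quantities $F_{\tau+}$ and $F_{\tau-}$. So $|F_\tau/F_{\tau\pm}-1|\le\epsilon$, which gives $F_\tau\ne0$ and $|F_{\tau\pm}/F_\tau-1|\le2\epsilon$. Iterating over the sites of $D$, we get
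$$
|F_{\tau\omega}/F_\tau-1|\le e^{2\epsilon\xi}-1 .
$$
By Lemma 3.2, $F_\tau=\hat EF_{\tau\omega}$ and $F_{\tau'}=\hat E[F_{\tau\omega}e^{h\,\partial M}]$. Therefore
$$
\frac{F_{\tau'}}{F_\tau}-1=\hat E\Big[\frac{F_{\tau\omega}}{F_\tau}\big(e^{h\,\partial M}-1\big)\Big]. \tag{5}
$$
The modulus of the right side is at most $|h|\,\hat E[\xi e^{(2\epsilon+|h|)\xi}]$, which is at most $\epsilon$ by (3). This proves (4).

Now take $I=Q$, so that $\hat E\,\partial M=W(\tau')-W(\tau)$. The right side of (5) differs from $h\hat E\,\partial M$ by at most
$$
(2\epsilon|h|+|h|^2)\,\hat E\big[\xi^2e^{(2\epsilon+|h|)\xi}\big]\le Cs^3|h|^2 .
$$
Let $f_\tau$ be the analytic logarithm of $F_\tau$ that vanishes at $0$. Using (4) to pass to logarithms, we see that $f_\tau-hW(\tau)$ changes by at most $Cs^3|h|^2$ when one spin of $\tau$ is flipped.

Put $G=(f_++f_-)/2$, where $\pm$ are the two constant configurations on $Q$. Spin-flip symmetry gives $W(-)=-W(+)$ and $f_-(h)=f_+(-h)$. Thus $G$ is even with real Taylor coefficients, and
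$$|f_\tau-G-hW(\tau)|\le C|Q|s^3|h|^2 .$$
Averaging $F_\tau=e^{f_\tau}$ over $\tau$ completes the proof. If $Q$ is empty, simply take $G=\log\varphi$. ∎

## 4. Exponential bounds for the first zeros

Recall that $\lambda=A\beta^{-\alpha}$.

**Theorem 4.1.** *Assume (H) and let $\varepsilon\in(0,1)$. There is $\beta_0>0$ such that the following holds for every $\beta\in(0,\beta_0)$ and all $n$ large enough, depending on $\beta$ and $\varepsilon$. For $t\ge n^{1/4}$,*
$$
\mathbb P\Big(y_n\le\frac\pi{2t}\Big)\le e^{-(1-\varepsilon)\lambda t},\qquad
\mathbb P\Big(\zeta_n\le\frac\pi{t}\Big)\le e^{-(1-\varepsilon)\lambda t}. \tag{6}
$$
*For $n^{1/4}\le t\le n$,*
$$
\mathbb P\Big(y_n\le\frac\pi{2t}\Big)\ge e^{-(1+\varepsilon)\lambda t}. \tag{7}
$$

The mechanism is as follows. A region whose magnetization can reach $t$ has probability at most about $e^{-\lambda t}$, whatever the signs of its couplings. By Lemma 3.1, it cannot create a nonimaginary zero within distance about $\pi/t$ of the origin. For the same cost, a ferromagnetic region can be made to behave as a single spin of size $t$. Such a region contributes a factor close to $\cosh(ht)$, which vanishes at $i\pi/(2t)$.

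In both proofs, $\eta\in(0,1/4)$ is small in terms of $\varepsilon$. Limits are taken as $n\to\infty$ with $\beta$ fixed, uniformly in $t$. By (H), there are $C_\eta,c'_\eta\in(0,\infty)$ such that
$$
\mathbb E\,e^{(1-\eta)|J|^\alpha}\le C_\eta,\qquad \mathbb P(J\ge u)\ge c'_\eta e^{-(1+\eta)u^\alpha}\quad(u\ge0). \tag{8}
$$

*Proof of (6).* We choose three constants, in this order and independently of $\beta$:

- $R$ such that $\gamma:=\sum_{j>R}je^{-2j}$ satisfies $A_1\gamma\le\eta\delta^\alpha/16$;
- $\theta\in(0,1]$ such that $\theta(2R+1)^d\le\eta\delta^\alpha/16$;
- $L$ such that $a:=a(L,\theta)\ge(1-\eta)A$.

Call a subset of $T$ *admissible* if each of its components has at least $s$ sites. The empty set is admissible. Let $Q$ maximize $w$ among admissible sets, with ties broken in a fixed order, and put $N=|Q|$. Then $w(Q)\ge0$. Moreover, $w(U)\le0$ whenever $U$ is disjoint from $Q$ and $Q\cup U$ is admissible. In particular, $Q$ is shielding. Define
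$$
X=\bigcup_{x\in Q}B(x,R),\qquad \Theta=m_L(X;|K|)+\gamma N .
$$

*The size of $W$.* Apply Lemma 3.2 with $I=Q$ and a single disagreement. The set $Q\cup\Delta$ is admissible, so $\Delta$ is at least half cold. Consequently (2) now holds for every $j\ge1$.

Write $M_U=\sum_{x\in U}\sigma_x$. Flipping one spin of $Q$ changes $W$ by at most $2(1+\hat E|\Delta|)\le4$. It changes $\langle M_{X^c}\mid\sigma_Q\rangle$ by at most $2\gamma$, because $\Delta$ can meet $X^c$ only if $|\Delta|>R$. Both functions are odd in $\sigma_Q$, so
$$
|W|\le2N,\qquad |\langle M_{X^c}\mid\sigma_Q\rangle|\le\gamma N. \tag{9}
$$

To control $M_X$, we condition outside separated boxes, a use of the Markov property that is familiar from estimates for local patterns [5]. Split $X$ into at most $(4L+3)^d$ classes $X_i$, within each of which the mutual $\ell^\infty$-distances are at least $2L+2$. Given the spins outside the boxes $B(x,L)$, $x\in X_i$, the spins of $X_i$ are independent. By (F1), their conditional means are bounded in modulus by $b_L(x;|K|)$. Therefore
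$$
\big\langle\big(|M_{X_i}|-m_L(X_i;|K|)\big)_+\big\rangle\le|X_i|^{1/2}.
$$
Summing over the classes, and using (9) and Jensen's inequality, we obtain
$$
\langle(|W|-\Theta)_+\rangle\le C_{L,R}\sqrt N. \tag{10}
$$

*The zeros.* Put $t'=(1-\eta)t$ and suppose that $\Theta\le t'$. Then $N\le t'/\gamma$. Let $Y$ be $W$ truncated to $[-t',t']$; its law is symmetric.

For large $n$, the disc $|h|\le2\pi/t'$ lies in the domain of Proposition 3.3. On this disc, $|hW|\le4\pi/\gamma$ by (9), and $r=O(s^3/t)$. Together with (10), this gives
$$
|\psi(h)-\langle\cosh(hY)\rangle|=O\big(s^3/t+t^{-1/2}\big)=o(1).
$$
Lemma 3.1, applied with $t'$, shows that $y_n>\pi/(2t)$ and $\zeta_n>\pi/t$. So both probabilities in (6) are at most $\mathbb P(\Theta>t')$.

*The tail of $\Theta$.* Put $\Sigma=\sum_{e\in E_L(X)}|K_e|^\alpha$. At least half of the sites of $Q$ are hot, so $\Sigma\ge\delta^\alpha N/4$. By (1) and the choice of $R$ and $\theta$,
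$$
a\Theta\le\Sigma+\tfrac18\eta\delta^\alpha N\le(1+\eta)\Sigma-\tfrac18\eta\delta^\alpha N .
$$
With $\lambda'=(1-\eta)a\beta^{-\alpha}/(1+\eta)$, this becomes
$$
\lambda'\Theta\le(1-\eta)\sum_{e\in E_L(X)}|J_e|^\alpha-c_1\beta^{-\alpha}N,
$$
where $c_1>0$ does not depend on $\beta$.

We have $|E_L(X)|\le C_{L,R}N$. Summing over the possible values of $Q$ and using (8), we find
$$
\mathbb E\,e^{\lambda'\Theta}\le\sum_{Q\text{ admissible}}z^{|Q|},\qquad z=C_\eta^{C_{L,R}}e^{-c_1\beta^{-\alpha}} .
$$
For small $\beta$, we have $4d^2z\le e^{-2}$. Decomposing $Q$ into its components and using (F3), the last sum is at most
$$\exp\Big(V\sum_{j\ge s}e^{-2j}\Big)\le e .$$
Thus $\mathbb P(\Theta>t')\le\exp\big(1-(1-\eta)^3\lambda t/(1+\eta)\big)$, which proves (6). ∎

*Proof of (7).* We work with $n^{1/4}\le t\le2n$ and $\beta\le1$. Take $\ell=\lceil t^{1/(2d)}\rceil$, and let $\rho$ and $K^*$ be given by Lemma 2.2. Let $q$ be the least integer with $\rho(q\ell)^d\ge t$.

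For large $n$, the box $\Lambda=\{0,\dots,q\ell\}^d$ fits in $T$. It consists of $q^d$ cells, and $|\Lambda|=(1+o(1))t/\rho$. Let $\Gamma$ be the union of the boundaries of these cells. It is connected and has $O(t/\ell)$ sites. Consider the event $\mathcal E$ defined by four conditions:

1. on the edges touching the interior of each cell, $K$ is at least the translate of $K^*$;
2. $K_e\ge\log V$ on the edges with both endpoints in $\Gamma$;
3. $|K_e|\le V^{-3}$ on the edges with exactly one endpoint in $\Lambda$;
4. $\Lambda$ is shielding.

*The probability of $\mathcal E$.* The first three conditions concern disjoint sets of edges. By (8), the first one has log-probability at least
$$-(1+\eta)^2\lambda t-C't-o(t),$$
where $C'$ depends on $\eta$ and $\rho$ but not on $\beta$. Since $\log V=O(\log t)$, the second has log-probability $-O\big((t/\ell)(\log t)^\alpha\big)=-o(t)$. By (H), the third has log-probability $-O(t^{1-1/d}\log t)=-o(t)$.

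Condition on these three events, and put $\pi_\beta=\mathbb P(\beta|J|>\delta)$. If $U\subset T\setminus\Lambda$ has $j$ sites and $w(U)>0$, then at least $j/4$ of the at most $2dj$ edges touching $U$ satisfy $|K_e|>\delta$. None of those edges touches $\Lambda$. By (F3), the fourth condition fails with conditional probability at most
$$
V\sum_{j\ge s}\big(4d^2\,4^d\,\pi_\beta^{1/4}\big)^j ,
$$
which is at most $1/2$ for small $\beta$. Since $\lambda\to\infty$ as $\beta\to0$, we conclude that, for small $\beta$ and large $n$,
$$
\mathbb P(\mathcal E)\ge e^{-(1+\eta)^3\lambda t}. \tag{11}
$$

*An imaginary zero on $\mathcal E$.* Apply Proposition 3.3 with $Q=\Lambda$. By the third condition, cutting the edges that leave $\Lambda$ changes all probabilities by factors $1+O(V^{-2})$. Hence $W=M_\Lambda+O(1/V)$. Moreover, the law of $\sigma_\Lambda$ is within $o(1)$, in total variation, of the free Gibbs measure $\nu$ on $\Lambda$.

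The measure $\nu$ is ferromagnetic. By (F2) and the second condition, two adjacent spins of $\Gamma$ differ with $\nu$-probability at most $V^{-2}$. So $\sigma$ is constant on $\Gamma$ with probability $1-o(1)$.

Given $\sigma\equiv+1$ on $\Gamma$, the cells are independent. By (F1) and Lemma 2.2, the conditional mean $t_*$ of $M_\Lambda$ satisfies $t\le t_*\le|\Lambda|$. The conditional variance is at most $q^d\ell^{2d}=O(t^{3/2})$. By symmetry, it follows that $|W|/t_*\to1$ in Gibbs probability, uniformly on $\mathcal E$.

At $y=(1+\eta)\pi/(2t_*)$, we have $r(iy)=O(s^3/t)=o(1)$. Therefore
$$
\psi(iy)=\cos\big((1+\eta)\pi/2\big)+o(1)<0 .
$$
The function $\psi$ is real on the imaginary axis and $\psi(0)=1$. Hence $y_n\le(1+\eta)\pi/(2t)$ on $\mathcal E$. Replacing $t$ by $(1+\eta)t$ in (11) proves (7). ∎

## 5. Derivatives of the pressure

### 5.1. The main result

**Theorem 5.1.** *Let $d\ge2$, assume (H), and let $\varepsilon\in(0,1)$. There is $\beta_0>0$ such that, for every $\beta\in(0,\beta_0)$, the pressure $p$ is infinitely differentiable on $\mathbb R$ and, for all sufficiently large even $k$,*
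$$
\Big(\frac{2(1-\varepsilon)\beta^\alpha}{\pi A}\Big)^k(k!)^2\le(-1)^{k/2+1}p^{(k)}(0)\le\Big(\frac{2(1+\varepsilon)\beta^\alpha}{\pi A}\Big)^k(k!)^2 .
$$
*In particular, the Taylor series of $p$ at $0$ has radius of convergence zero, and $p$ is not analytic there.*

The smoothness is known [7]. We recover it below because a quantitative approximation by tori is needed.

### 5.2. Proof of Theorem 5.1

The first lemma expresses derivatives through zeros. It holds on any finite graph.

**Lemma 5.2.** *Let $Z$ be an Ising partition function with real couplings on $v$ sites, and define $y$ and $\zeta$ as in the Introduction. For even $k\ge2$,*
$$
y^{-k}-v(\zeta^{-k}+1)\le(-1)^{k/2+1}\frac{(\log Z)^{(k)}(0)}{(k-1)!}\le v\,(y^{-k}+\zeta^{-k}+1).
$$

*Proof.* The function $Z$ is even and of exponential type. Hadamard's factorization shows that the middle expression equals $\sum_z(i/z)^k$, where the sum runs over all zeros with multiplicity. Each purely imaginary zero contributes $|z|^{-k}>0$.

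Since $e^{vh}Z(h)$ is a polynomial of degree $v$ in $e^{2h}$ with nonzero constant term, the zeros form $v$ classes modulo $i\pi$, counted with multiplicity. Either all zeros of a class are purely imaginary, or none is. Within one class, the zeros other than the nearest to the origin contribute in modulus at most
$$2\sum_{j\ge0}\big((j+\tfrac12)\pi\big)^{-k}\le1 .$$
Both bounds follow. ∎

The second lemma shows that a torus of side $k^2$ is large enough.

**Lemma 5.3.** *For small $\beta$, the function $p$ is infinitely differentiable, and*
$$\frac{p^{(k)}(0)-p_{k^2}^{(k)}(0)}{k!}\longrightarrow0\qquad(k\to\infty).$$

*Proof.* By translation invariance, $p_n'(h)=\mathbb E\langle\sigma_0\rangle_h$. Put $j=\lfloor n/2\rfloor-2$, and use the same couplings on $E_j(\{0\})$ in the tori of sides $n$ and $n+1$. Apply Lemma 3.2 to any two boundary conditions on $B(0,j)$.

A disagreement at $0$ requires a self-avoiding path of $j$ steps in $\Delta$, starting at $0$. The sites at even positions of this path are pairwise nonadjacent, so they are hot or cold independently. For small $\beta$, a site is hot with probability at most $2d\delta$. Thus, for all real $h$,
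$$
|p'_{n+1}(h)-p'_n(h)|\le2(2d)^j(4d\delta)^{j/2}\le Ce^{-n/2}.
$$

For real $x$ and $|y|\le1/V$, we have $\operatorname{Re}\langle e^{iyM}\rangle_x\ge\cos1>1/2$. Hence $p_n'$ extends analytically to the strip $|\operatorname{Im}h|\le n^{-d}$, where it is bounded by $2$. By the three-lines theorem, $|p'_{n+1}-p'_n|\le Ce^{-n/4}$ on the strip $|\operatorname{Im}h|\le\frac12(n+1)^{-d}$. Cauchy's estimate now gives, for real $h$ and $k\ge1$,
$$
|p_{n+1}^{(k)}(h)-p_n^{(k)}(h)|\le C\,k!\,\big(2(n+1)^d\big)^ke^{-n/4}.
$$
For each $k$, this bound is summable in $n$, so $p$ is smooth and the derivatives converge. For large $k$ and $n\ge k^2$, the bound is at most $Ck!\,e^{-n/8}$, which proves the last assertion. ∎

*Proof of Theorem 5.1.* Apply Theorem 4.1 with a small $\varepsilon'\le1/4$ and with $n=k^2$, so that $n^{1/4}=\sqrt k$.

If a nonnegative variable $U$ satisfies $\mathbb P(U\ge t)\le e^{-(1-\varepsilon')\lambda t}$ for $t\ge\sqrt k$, then
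$$\mathbb EU^k\le k^{k/2}+k!\,((1-\varepsilon')\lambda)^{-k}.$$
So (6) gives, for large $k$,
$$
\mathbb E\,y_n^{-k}\le2\,k!\Big(\frac{2}{(1-\varepsilon')\pi\lambda}\Big)^k,\qquad
\mathbb E\,\zeta_n^{-k}\le2\,k!\Big(\frac{1}{(1-\varepsilon')\pi\lambda}\Big)^k .
$$
For large $k$, the value $t=k/\lambda$ is allowed in (7). Since $k!\le ek(k/e)^k$, we get
$$
\mathbb E\,y_n^{-k}\ge\Big(\frac{2k}{\pi\lambda}\Big)^ke^{-(1+\varepsilon')k}\ge\frac{k!}{ek}\Big(\frac{2e^{-\varepsilon'}}{\pi\lambda}\Big)^k .
$$
We have $2e^{-\varepsilon'}(1-\varepsilon')>1$, while $V=k^{2d}$ grows only polynomially. Hence
$$V(\mathbb E\,\zeta_n^{-k}+1)=o(\mathbb E\,y_n^{-k}).$$
Take expectations in Lemma 5.2 and divide by $V$. Derivatives and expectation commute by the uniform strip bound in the proof of Lemma 5.3. Using that lemma, we obtain, for large even $k$,
$$
\frac{\mathbb E\,y_n^{-k}}{2V}\le(-1)^{k/2+1}\frac{p^{(k)}(0)}{(k-1)!}\le2\,\mathbb E\,y_n^{-k}.
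$$
The theorem follows by choosing $\varepsilon'$ small in terms of $\varepsilon$. ∎

## 6. The diluted $\pm J$ model

We now drop (H). Let $J$ take the values $+1,-1,0$ with probabilities $u/2,\ u/2,\ 1-u$. When the clusters of nonzero couplings are finite, the factorization of Section 3 is unnecessary.

**Theorem 6.1.** *For every $d\ge2$ there are $\beta_1,u_1>0$ with the following property. For all $\beta\ge\beta_1$ and $0<u\le u_1$, the pressure is infinitely differentiable, and its Taylor series at $h=0$ has radius of convergence zero.*

*Proof.* Put $\chi=\log(1/u)$. Let $\mathcal C$ be the cluster of the origin in the graph of nonzero couplings. By (F3), $\mathbb P(|\mathcal C|\ge N)\le(4d^2u)^{N-1}$. So, for small $u$, we have $\mathbb E\,e^{\chi|\mathcal C|/1.01}<\infty$. The partition function factorizes over the clusters, whence
$$
p(h)=\mathbb E\big[|\mathcal C|^{-1}\log Z_{\mathcal C}(h)\big].
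$$
As in Lemma 5.3, the $k$th derivative of the integrand is at most $2k!\,|\mathcal C|^k$ in modulus. We may therefore differentiate any number of times under the expectation.

Lemma 3.1, with no error term and with $\eta\downarrow0$, gives $\zeta_{\mathcal C}\ge\pi/|\mathcal C|$. Consequently,
$$
\mathbb E\,\zeta_{\mathcal C}^{-k}\le C_u\,k!\Big(\frac{1.01}{\pi\chi}\Big)^k. \tag{12}
$$

Let $G_m\subset\mathbb Z^d$ be the planar $m\times m$ grid with every edge subdivided once, placed so as to contain the origin. It has $N=3m^2-2m$ sites and at most $4N/3$ edges. For small $u$, the probability that $\mathcal C=G_m$ with all couplings positive is at least
$$(u/2)^{4N/3}(1-u)^{2dN}\ge e^{-1.4\chi N}.$$

On this event, (F2) and Peierls' estimate in a square give $\langle\sigma_x\sigma_{x'}\rangle\ge1-10^{-4}$ for all $x,x'\in G_m$, provided $\beta\ge\beta_1$, where $\beta_1$ does not depend on $m$. Hence $|M|\ge0.99N$ with Gibbs probability at least $0.99$. When $|M|\ge0.99N$, we have $\cos(0.55\pi M/N)<-0.13$. So $\langle\cos(0.55\pi M/N)\rangle<0$, and $y_{\mathcal C}\le0.55\pi/N$.

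Let $k$ be an even integer nearest to $1.4\chi N$. As $m\to\infty$,
$$
\mathbb E\big[|\mathcal C|^{-1}y_{\mathcal C}^{-k}\big]\ge\frac1N\Big(\frac{N}{0.55\pi}\Big)^ke^{-1.4\chi N}=k!\Big(\frac{1}{0.77\pi\chi}\Big)^ke^{o(k)} .
$$
Since $1/0.77>1.01$, this dominates (12). By Lemma 5.2, $|p^{(k)}(0)/k!|^{1/k}\to\infty$ along these values of $k$. ∎
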